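\documentclass[a4paper,11pt]{article}
\usepackage[a4paper,hmargin={2.54cm,2.54cm},vmargin={3.17cm,3.17cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tmu}{\tilde\mu}
\newcommand{\tpsi}{\tilde\psi}
\newcommand{\jx}{\langle x\rangle}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\numberwithin{lemma}{section}
\numberwithin{theorem}{section}

\begin{document}

\begin{center}
\Large\textbf{A large time asymptotics for the Novikov--Veselov equation at the ground state energy: line solitons from localized data}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\textbf{Abstract.} We study the Novikov--Veselov equation at a negative energy $E$ for Schwartz initial data whose Schr\"odinger operator has $E$ as its lowest eigenvalue. The scattering data then have a pole along the unit circle. We prove that every such solution approaches, uniformly in the plane, an explicit function determined by the far field of the initial ground state. The solution does not decay. It develops three line solitons which meet in a Y--shaped junction and lengthen at constant speed, and all its Sobolev norms grow at least like $|t|^{1/2}$.

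\section{Introduction}
The subject of this paper is the Cauchy problem for the Novikov--Veselov equation
\begin{equation}\label{NV}
\begin{gathered}
\partial_t v=4\Re\left(4\partial_z^3v+\partial_z(vw)-E\partial_zw\right),\qquad
\partial_{\bar z}w=-3\partial_zv,\\
v=\bar v,\qquad E<0,\qquad v(x,0)=v_0(x),\qquad x\in\R^2,\quad z=x_1+ix_2 .
\end{gathered}
\end{equation}
It is the two--dimensional analog of KdV associated with the operator $L=-\Delta+v$ at the single energy $E$ (see \cite{M}, \cite{NV}). By scaling we take $E=-1$. A solution on an interval $I$ is a function $v$ which belongs to $C^1(I;H^k(\R^2))$ for all $k$, with $w=-3\partial_{\bar z}^{-1}\partial_zv$ defined by the Fourier transform.

Our assumptions on the initial data are
\begin{subequations}\label{data}
\begin{align}
&\bullet\ v_0\text{ is a real function of the Schwartz class},\\
&\bullet\ \text{the bottom of the spectrum of }-\Delta+v_0\text{ is }E=-1.\label{threshold}
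\end{align}
\end{subequations}
Every real Schwartz function which is negative somewhere has exactly one positive multiple satisfying \eqref{data}. Let $\phi_0>0$ be the ground state, let $\omega=\omega(\theta)=(\cos\theta,\sin\theta)$, and put
\begin{equation}\label{farfield}
f(\theta)=-\int_{\R^2}v_0(x)\phi_0(x)e^{x\cdot\omega}\,dx .
\end{equation}
This is the far field pattern of $\phi_0$. It is continuous, and we shall see that it is positive. Define
\begin{equation}\label{model}
\tau(x,t)=\int_0^{2\pi}e^{x\cdot\omega+2t\cos3\theta}\,\frac{d\theta}{f(\theta)},\qquad V=-2\Delta\ln\tau .
\end{equation}

Our main result (Theorem \ref{main}) states that under \eqref{data} the solution exists for all times and
\begin{equation}\label{mainformula}
\sup_{x\in\R^2}|v(x,t)-V(x,t)|\to0\quad\text{as }t\to\pm\infty,
\end{equation}
together with all derivatives in $x$. To describe the resulting shape, let
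\[
\Sigma=\bigcup_{j=0}^2e^{2\pi ij/3}\,[-18,0]\subset\mathbb C=\R^2 .
\]
We deduce in Theorem \ref{shape} that $v$ tends to zero away from $t\Sigma$. Along each of the three segments of $t\Sigma$ it converges to KdV solitons, whose depth falls linearly from $3/2$ at the center to $0$ at the tip. Near the origin it converges to a stationary junction of three solitons. The initial data affect this picture only through bounded shifts, which are given explicitly by $f$. In particular,
\[
\|v(t)\|_{L^\infty}\to2,\qquad \liminf_{|t|\to\infty}|t|^{-1/2}\|v(t)\|_{H^s}>0\quad\text{for every }s\in\R .
\]
We do not obtain a rate of convergence in \eqref{mainformula}.

The starting point of this work is the theorem of Kazeykina \cite{K}. She proved that $|v|\leqslant C\ln(3+|t|)(1+|t|)^{-3/4}$ for Schwartz data whose Faddeev determinant has no zeros, and found the slowest decay at the velocities which are the tips of $\Sigma$. Non--singular scattering data are the setting of the theory of Grinevich and S.P.~Novikov \cite{GN} for energies below the ground state. Condition \eqref{threshold} is the boundary of that regime, and there the determinant vanishes on the whole unit circle. We know of no earlier large time asymptotics for \eqref{NV} with Schwartz initial data and singular scattering data.

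Kazeykina and Klein \cite{KK} asked whether solutions beyond the small data regime resolve into traveling waves. Traveling waves decaying like $|x|^{-3-\varepsilon}$ do not exist \cite{K2}. Our result shows that localized data can nevertheless generate line solitons. Y--shaped solutions of \eqref{NV} were known as exact solutions which are non--localized at all times \cite{Ch}.

The situation at $E=0$ is different. There the data with $L\geqslant0$, including the borderline ones, give global solutions \cite{MP} which obey dispersive bounds \cite{NPT}. The explicit zero energy solutions which blow up in finite \cite{TT} or infinite \cite{KM2} time are rational and have negative spectrum. For the local theory see \cite{KM1}, \cite{CCR}.

The proof starts with the Moutard transformation by the ground state. It gives a generalized analytic function which vanishes on the polar circle and nowhere else. We express the reciprocal of the ground state through the normal derivative of this function, and find the limit of that derivative by a compactness argument. Faddeev eigenfunctions, their $\bar\partial$--equation and their time dynamics are taken from \cite{GN}, \cite{N}, \cite{G}. For the Moutard transformation of \eqref{NV} see \cite{AN}, \cite{TT}. Generalized analytic functions with contour poles were studied in \cite{GN}, \cite{GRN}, in the latter by a Moutard transformation in the spectral variable. The proof of inequality \eqref{positive} adapts an idea of Astala and P\"aiv\"arinta \cite{AP}.

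\section{The ``scattering'' transform at the ground state energy}\label{scattering}
From now on \eqref{data} is assumed. The lemmas of this section are proved in Section \ref{proofs1}. Put $\jx=(1+|x|^2)^{1/2}$ and
\[
H=-\Delta+1+v,\qquad A=8(\partial_z^3+\partial_{\bar z}^3)+2(w\partial_z+\bar w\partial_{\bar z}),\qquad B=4\Re\partial_zw .
\]
Equation \eqref{NV} has the Manakov form
\begin{equation}\label{manakov}
\partial_tH=[A,H]+BH=-A^*H-HA .
\end{equation}

\begin{lemma}\label{local}
Problem \eqref{NV} has a unique solution on a maximal interval $I\ni0$, and $I=\R$ if $\sup_{t\in I}\|v(t)\|_{C^2}<\infty$. Locally uniformly in $t$, the functions $v$, $\partial_tv$ and all their $x$--derivatives are $O(\jx^{-3})$. Moreover $H(t)\geqslant0$, and the solution of $\partial_t\phi=A\phi$, $\phi|_{t=0}=\phi_0$, spans the kernel of $H(t)$. Locally uniformly in $t$,
\begin{equation}\label{phibounds}
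C^{-1}\jx^{-1/2}e^{-|x|}\leqslant\phi\leqslant C\jx^{-1/2}e^{-|x|},\qquad|\nabla\phi|\leqslant C\phi .
\end{equation}
\end{lemma}

The spectral parameter is $\sigma=\theta+iy$ in the half--cylinder $\Pi=\{\theta\in\R/2\pi\mathbb Z,\ y>0\}$, with boundary $T=\{y=0\}$. The variable $\lambda=e^{i\sigma}$ identifies $\Pi$ with the punctured unit disk and $T$ with the unit circle. The symbols $\partial$, $\bar\partial$ and the prime refer to $\sigma$. With $\omega^\perp=(-\sin\theta,\cos\theta)$ we set
\[
\zeta(\sigma)=(\cos\sigma,\sin\sigma)=\omega\cosh y+i\omega^\perp\sinh y,\qquad
W(\sigma;x,t)=x\cdot\zeta(\sigma)+2t\cos3\sigma .
\]

\begin{lemma}\label{direct}
The function $f$ is positive. For $t\in I$ and $\sigma\in\Pi$ there is a solution $\psi=e^W\mu$ of $H\psi=0$ with the following properties.
\begin{enumerate}
\item[(i)] We have $\mu\to1$ and $\nabla_x\mu\to0$ as $|x|\to\infty$, and also, uniformly in $x$, as $y\to\infty$.
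\item[(ii)] We have $\bar\partial\psi=r\bar\psi$, where $r=r(\sigma)$ does not depend on $x,t$. The function $r+\frac{i}{2y}$ is smooth on $\Pi\cup T$, $r=O(e^{-jy})$ as $y\to\infty$ for every $j$, and $r(\sigma+\pi)=-\overline{r(\sigma)}$.
\item[(iii)] As $y\to0$, uniformly in $\theta$ and locally uniformly in $x$,
\begin{equation}\label{residue}
y\,\psi\to\frac{2\pi\phi(x,t)}{f(\theta+\pi)} .
\end{equation}
For suitable numbers $c=c(\sigma,t)$, the function $\psi-c\phi$ and its gradient tend to zero in the same sense and stay bounded on every half--plane $x\cdot\omega\leqslant\mathrm{const}$.
\end{enumerate}
\end{lemma}

Let $\partial_\perp=\omega^\perp\cdot\nabla_x$. The Moutard transformation by $\phi$ is given by
\begin{equation}\label{moutard}
\tilde v=v-2\Delta\ln\phi,\qquad
\tpsi=e^W\tmu=-\frac{i}{\phi(x)}\int_0^\infty(\phi\,\partial_\perp\psi-\psi\,\partial_\perp\phi)(x-s\omega)\,ds .
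\end{equation}
We write $\tilde H=-\Delta+1+\tilde v$, and note that $\tilde H(1/\phi)=0$.

\begin{lemma}\label{partner}
We have $\tilde H\tpsi=0$ and $\bar\partial\tpsi=-r\overline{\tpsi}$. Uniformly in $\theta$ and locally uniformly in $x$, $\tmu\to1$ as $y\to\infty$ and $\tpsi\to0$ as $y\to0$. Finally,
\begin{equation}\label{positive}
\Re\big(\mu\overline{\tmu}\big)>0\quad\text{for all }x,\ t\in I,\ \sigma\in\Pi .
\end{equation}
\end{lemma}

The next lemma concerns the singular coefficient alone. Put $\rho=-r-\frac{i}{2y}$.

\begin{lemma}\label{boundary}
Let $\chi=h+ig$, with $h,g$ real, be continuous on $\Pi\cup T$, vanish on $T$ and satisfy $\bar\partial\chi=-r\bar\chi$ in $\Pi$. Then $h\in C^2$ and $\Phi=\chi/y\in C^1$ up to $T$. On $T$ we have $\Phi=h_y$, and $\Phi_y=\frac i3\Phi_\theta$ wherever $\Phi=0$. For $y\leqslant3$, with $C$ depending only on $r$,
\begin{equation}\label{hg}
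|\Delta_\sigma h|\leqslant\frac{C|\chi|}{y},\qquad
g(\theta+iy)=\frac1y\int_0^ys\,e^{-2\int_s^y\Im\rho}\,(h_\theta-2h\Re\rho)(\theta+is)\,ds ,
\end{equation}
where the integral in the exponent is taken along the same vertical segment.
\end{lemma}

We apply this to $\chi=\tpsi$ and introduce
\begin{equation}\label{Qdef}
Q(\sigma;x,t)=e^{-W}(h_y+ih_\theta)=2ie^{-W}\partial h=i\left(\partial\tmu+W'\tmu-\bar r\tmu\right).
\end{equation}
By \eqref{hg}, for $y\leqslant3$ and with $C$ independent of $x,t$,
\begin{equation}\label{Qest}
|\bar\partial Q|\leqslant\frac{C|\tmu|}{y},\qquad
|\tpsi(\theta+iy)|\leqslant C\int_0^y\big|e^WQ\big|(\theta+is)\,ds .
\end{equation}
On $T$ the function $Q=\lim_{y\to0}\tmu/y$ is real, and it is nonnegative by \eqref{residue} and \eqref{positive}.

Now let $Z(\sigma)=\tpsi(\sigma)\psi(\sigma+\pi)=\tmu(\sigma)\mu(\sigma+\pi)$. By the symmetry of $r$, the function $\bar\partial Z=-2\Re\big(r\overline{\tpsi(\sigma)}\psi(\sigma+\pi)\big)$ is real. Hence $\Re\int_0^{2\pi}Z(\theta+iy)\,d\theta$ does not depend on $y$. Comparing the limits $y\to\infty$ and $y\to0$ gives the exact formula
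\begin{equation}\label{representation}
\frac1{\phi(x,t)}=\int_0^{2\pi}e^{W(\theta;x,t)}\,Q(\theta;x,t)\,\frac{d\theta}{f(\theta)} .
\end{equation}
It differs from the definition of $\tau$ only by the factor $Q$.

\section{The phase of the model solution}\label{phase}
The function $V$ is the Moutard transform of the zero potential by $\tau$. Its behavior is governed by the maxima of the phases
\[
p(\theta)=u\cdot\omega(\theta)+2s\cos3\theta,\qquad(u,s)\in\R^3\setminus0 .
\]

\begin{lemma}\label{maxima}
If $p$ has two distinct global maxima on $T$, then they are non--degenerate and are exchanged by a reflection of $T$ which preserves $p$. For $s=1$ this is possible only if $u\in\Sigma$. For $s=1$ and $u=(-\gamma,0)$ the global maxima are $0,\pm2\pi/3$ if $\gamma=0$. If $0<\gamma<18$, they are $\pi\pm\alpha$, where $\alpha\in(0,\pi/3)$ and $\sin^2\alpha=(18-\gamma)/24$.
\end{lemma}

\begin{proof}
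Write the two maxima as $\theta_0\pm\alpha$ with $0<\alpha<\pi$. We have $\alpha\neq\pi/2$, because $p(\theta+\pi)=-p(\theta)$. The odd part of $p(\theta_0+\xi)$ has the form $\sin\xi\,(a+b\cos^2\xi)$ and has a double zero at $\xi=\alpha$. Hence $a=b=0$. So $p$ is a polynomial of degree at most three in $c=\cos(\theta-\theta_0)$, and a maximum with $|c|<1$ is non--degenerate.

If $s=1$, this symmetry forces $\sin3\theta_0=0$ and $u\parallel\omega(\theta_0)$. After a rotation by a multiple of $2\pi/3$ we have $u=(-\gamma,0)$ and $p=8c^3-(6+\gamma)c$ with $c=\cos\theta$. This cubic has a local maximum in $(-1,1)$ exactly when $-6<\gamma<18$. It lies at $c_*=-\sqrt{(6+\gamma)/24}$ and has the value $16|c_*|^3$. The difference between this value and the value $2-\gamma$ at $c=1$ has the sign of $\gamma$.
\end{proof}

Let $\theta_j$ be all the local maxima of $p$ on $T$; the local minima are then $\theta_j+\pi$. Put
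\begin{equation}\label{mp}
m_p(\sigma)=\prod_j\frac{1+e^{i(\sigma-\theta_j)}}{1-e^{i(\sigma-\theta_j)}},\qquad q_p=ip'm_p .
\end{equation}
On $T$ we have $\arg m_p=-\frac\pi2\sgn p'$ outside a finite set, since both sides are piecewise constant with the same jumps and with mean zero. Therefore
\[
q_p(\theta)=|p'(\theta)|\prod_j\Big|\cot\frac{\theta-\theta_j}2\Big|\quad\text{on }T .
\]
This function is continuous, has finitely many zeros, and is positive at non--degenerate local maxima of $p$. By Lemma \ref{maxima}, \emph{either $p$ has a single global maximum, or $q_p$ takes the same positive value at all global maxima.}

\section{Asymptotics for the solution of the Cauchy problem}\label{asymptotics}
Put $N=1+|x|+|t|$. The following two lemmas are proved in Section \ref{proofs2}.

\begin{lemma}\label{bounds}
Uniformly in $x\in\R^2$ and $t\in I$, we have $0\leqslant Q\leqslant CN$ on $T$, and every $x$--derivative of $\ln\phi$ of positive order is bounded.
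\end{lemma}

Since $1+v=\Delta\phi/\phi$, it follows that $v$ and its $x$--derivatives are uniformly bounded. Thus $I=\R$ by Lemma \ref{local}. For a sequence of points $(x_n,t_n)$ we write $N_n$, $W_n$, $Q_n$, $\tmu_n$ for the corresponding objects.

\begin{lemma}\label{limit}
The function $Q$ is strictly positive on $T$. Suppose that $N_n\to\infty$ and $W_n/N_n\to p$. Then, uniformly in $\theta\in T$ and for each fixed $x$,
\begin{equation}\label{Qlimit}
\frac{Q(\theta;x_n,t_n)}{N_n}\to q_p(\theta),\qquad
\frac{Q(\theta;x_n+x,t_n)}{Q(\theta;x_n,t_n)}\to1 .
\end{equation}
\end{lemma}

\begin{theorem}\label{main}
Let $v_0$ satisfy \eqref{data}, and let $V$ be defined by \eqref{farfield}, \eqref{model}. Then the solution of \eqref{NV} with $E=-1$ exists for all $t\in\R$, and for every multi--index $j$
\[
\sup_{x,t}|\partial_x^jv(x,t)|<\infty,\qquad
\lim_{t\to\pm\infty}\ \sup_{x\in\R^2}\big|\partial_x^j\big(v(x,t)-V(x,t)\big)\big|=0 .
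\]
\end{theorem}

\begin{proof}
Only the last assertion remains to be proved. Let $|t_n|\to\infty$ and let $x_n$ be arbitrary. It suffices to show that $\partial_x^j(v-V)(x_n,t_n)\to0$ along a subsequence, so we may assume that $W_n/N_n\to p\neq0$. By \eqref{representation} and \eqref{model}, the measures
\[
d\mathbb P_n=\phi(x_n,t_n)\,e^{W_n}Q_n\frac{d\theta}{f},\qquad
d\mathbb P_n^0=\frac{e^{W_n}}{\tau(x_n,t_n)}\frac{d\theta}{f}
\]
are probability measures on $T$.

Both concentrate on the set of global maxima of $p$. Indeed, given a small neighborhood of this set, choose a closed arc on which $q_p>0$ and on which $p$ exceeds its maximum outside the neighborhood. By \eqref{Qlimit}, the mass outside the neighborhood is exponentially small compared with the mass of this arc.

If the global maximum is unique, both measures converge to the same point mass. Otherwise $q_p$ has one and the same positive value at all global maxima. The density $d\mathbb P_n/d\mathbb P_n^0$ is proportional to $Q_n/N_n$, so $\mathbb P_n-\mathbb P_n^0\to0$ in total variation. In either case \eqref{representation} and the second limit in \eqref{Qlimit} give, for fixed $x$,
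\[
\frac{\phi(x_n,t_n)}{\phi(x_n+x,t_n)}=\int e^{x\cdot\omega}\,d\mathbb P_n+o(1)
=\int e^{x\cdot\omega}\,d\mathbb P_n^0+o(1)=\frac{\tau(x_n+x,t_n)}{\tau(x_n,t_n)}+o(1).
\]
The last ratio is at least $e^{-|x|}$. Hence $\ln(\phi\tau)(x_n+x,t_n)-\ln(\phi\tau)(x_n,t_n)\to0$.

The derivatives of $\ln\phi$ are bounded by Lemma \ref{bounds}. So are those of $\ln\tau$, because $|\partial_x^j\tau|\leqslant\tau$. The convergence therefore holds locally uniformly with all derivatives. It remains to note that $1+v=\Delta\phi/\phi$ and, since $\Delta\tau=\tau$, that $1+V=\tau\Delta(1/\tau)$.
\end{proof}

\section{Line solitons and growth of the norms}\label{solitons}
We consider $t\to+\infty$. The other limit is obtained by replacing $x,t,f(\theta)$ with $-x,-t,f(\theta+\pi)$.

\begin{theorem}\label{shape}
Under the assumptions of Theorem \ref{main} the following holds as $t\to+\infty$.
\begin{enumerate}
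\item[(i)] For every $\varepsilon>0$, $v(x,t)\to0$ uniformly on the set $\operatorname{dist}(x/t,\Sigma)\geqslant\varepsilon$.
\item[(ii)] Let $0<\gamma<18$ and $\kappa=\sin\alpha=\sqrt{(18-\gamma)/24}$, $0<\alpha<\pi/3$. Then, locally uniformly in $x$,
\[
v(x_1-\gamma t,x_2,t)\to-2\kappa^2\cosh^{-2}\Big(\kappa x_2+\frac12\ln\frac{f(\pi+\alpha)}{f(\pi-\alpha)}\Big).
\]
The same holds on the other two segments of $\Sigma$ after rotating $x$ and $\theta$ by $\pm2\pi/3$.
\item[(iii)] Locally uniformly in $x$,
\[
v(x,t)\to-2\Delta\ln\sum_{j=0}^2\frac{e^{x\cdot\omega(2\pi j/3)}}{f(2\pi j/3)} .
\]
\item[(iv)] $\|v(t)\|_{L^\infty}\to2$, and $\liminf t^{-1/2}\|v(t)\|_{H^s}>0$ for every $s\in\R$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{main} it is enough to prove (i)--(iii) for $V$. We have $V=-2(1-|\nabla\ln\tau|^2)$ and $\nabla\ln\tau(x_n,t_n)=\int\omega\,d\mathbb P_n^0$. In the region of (i) every limiting phase has a single global maximum by Lemma \ref{maxima}; this is also clear when $|x_n|/t_n\to\infty$. So $|\nabla\ln\tau|\to1$ there, which proves (i). Statements (ii) and (iii) follow by Laplace's method applied to $\tau$ and its derivatives, since the global maxima listed in Lemma \ref{maxima} have equal second derivatives.

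Next, $-2\leqslant V\leqslant0$, and $V=-2$ at the minimum point of $\tau(\cdot,t)$. This gives the first part of (iv). Let $\varphi_t=\varphi_1(x_1/t)\varphi_2(x_2)$, with nonnegative nonzero $\varphi_1\in C_0^\infty(-18,0)$ and $\varphi_2\in C_0^\infty(\R)$. By (ii) and bounded convergence, $t^{-1}\int v\varphi_t\,dx$ has a negative limit. Since $\|\varphi_t\|_{H^{-s}}\leqslant C_st^{1/2}$, the second part follows.
\end{proof}

\section{Proofs of Lemmas \ref{local}--\ref{boundary}}\label{proofs1}
We use the \emph{similarity principle} \cite{V} in the following form. If $m$ is continuous and $|\partial_{\bar\lambda}m|\leqslant\Lambda|m|$ in a disk, then $m=e^sm_0$, where $m_0$ is holomorphic and $\|s\|_{C^{1/2}}$ is bounded in terms of $\Lambda$ and the radius. In particular, the zeros of a nontrivial $m$ are isolated and have positive index. We denote by $G=\frac1{2\pi}K_0(|x|)$ the kernel of $(1-\Delta)^{-1}$; it satisfies $G\leqslant C|x|^{-1/2}e^{-|x|}$.

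\begin{proof}[Proof of Lemma \ref{local}]
By \cite{KM1} (see also \cite{CCR}), for $k\geqslant4$ and real $v_0\in H^k$ there is a solution in $C([-t_0,t_0];H^k)$, where $t_0>0$ depends only on $\|v_0\|_{H^k}$. Write \eqref{NV} as
\[
\partial_tv=Av-6(1+v)\mathcal Tv,\qquad\mathcal Tv=-\tfrac23\Re\partial_zw .
\]
Here $\mathcal T$ is a real skew--adjoint Fourier multiplier, homogeneous of degree one and smooth away from the origin. Calder\'on's commutator theorem \cite{C} states that $\|[\mathcal T,a]\|_{L^2\to L^2}\leqslant C\|\nabla a\|_\infty$. Thus $|\int a\,u\,\mathcal Tu|\leqslant C\|\nabla a\|_\infty\|u\|_2^2$. Together with Moser's product estimates this gives
\[
\frac d{dt}\|v\|_{H^k}^2\leqslant C_k\left(\|\nabla v\|_\infty+\|\nabla w\|_\infty\right)\|v\|_{H^k}^2,
\]
and a Gronwall inequality for the $L^2$ norm of the difference of two solutions. The kernel of the map $v\mapsto\nabla w$ is $O(|x|^{-3})$ at infinity, so $\|\nabla w\|_\infty\leqslant C\|v\|_{C^2}$. This proves the assertions about $I$.

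We now work on a compact time interval. The weights $a_R=\jx/(1+\jx/R)$ have derivatives bounded uniformly in $R\geqslant1$. The same commutator estimate gives $\frac d{dt}\int a_Rv^2\leqslant C+C\int a_Rv^2$, so $\int\jx v^2$ is bounded. Let $Y_b$ be the space of functions which are $O(\jx^{-b})$ with all derivatives. By interpolation, $v$ is bounded in $Y_{1/4}$.

Let $e^{t\mathcal L}$ be the linear group of \eqref{NV}. For large $j$ the kernels of $(1-\Delta)^{-j}e^{t\mathcal L}$ and $(1-\Delta)^{-j}\mathcal T$ are $O(\jx^{-3})$, since the singularity of their symbols at the origin is of degree one. The kernel of $(1-\Delta)^{-j}\partial_{\bar z}^{-1}\partial_z$ is $O(\jx^{-2})$. Hence for $0<b\leqslant3$ the operators $e^{t\mathcal L}$ and $\mathcal T$ preserve $Y_b$, and $v\in Y_b$ implies $vw\in Y_{3b/2}$. Duhamel's formula improves $b$ to $\min(3b/2,3)$. After finitely many steps $v\in Y_3$, and then $\partial_tv\in Y_3$ by the equation.

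The operator $A$ is a skew--adjoint operator with constant coefficients plus a smooth real vector field with bounded derivatives. So the equation $\partial_tu=Au$ is well posed in every $H^k$, in both time directions. By \eqref{manakov} it conserves $\langle u,Hu\rangle$. Therefore $H(t)\geqslant0$ and $H(t)\phi(t)=0$. Thus $\phi(t)$ is the ground state; it is simple, and positive by continuity in $t$. For large $|x|$ the functions $G\cdot(1-|x|^{-1/2})$ and $G\cdot(1+|x|^{-1/2})$ are respectively a supersolution and a subsolution for $H$. The maximum principle and Harnack's inequality give \eqref{phibounds}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{direct}]
The time is fixed in Steps 1--4. When $\theta$ is fixed we use the coordinates $x_1=x\cdot\omega$, $x_2=x\cdot\omega^\perp$.

\emph{Step 1: the integral equation.} Define the real functions
\begin{equation}\label{green}
G_\sigma(x)=G(x)+\frac i{4\pi}\int_{\bar\sigma}^\sigma e^{x\cdot\zeta(s)}\,ds
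=G(x)-\frac1{2\pi}\int_0^ye^{x_1\cosh s}\cos(x_2\sinh s)\,ds
\end{equation}
and $k_\sigma=e^{-x_1\cosh y}G_\sigma$. A partial Fourier transform in $x_2$ shows that
\[
\hat k_\sigma(\xi)=\big(|\xi|^2-\sinh^2y-2i\xi_1\cosh y\big)^{-1},
\]
and that for $x_1<0$
\begin{equation}\label{green2}
G_\sigma(x)=\frac1{2\pi}\int_y^\infty e^{x_1\cosh s}\cos(x_2\sinh s)\,ds .
\end{equation}
For bounded $y$ and $\xi$ we have $|\hat k_\sigma|\leqslant C(|\xi_1|+|\xi_2^2-\sinh^2y|)^{-1}$, which is bounded in $L^{7/5}_{loc}$. Hence $\hat k_\sigma$ is continuous in $\sigma\in\Pi\cup T$ with values in $L^{4/3}$. By scaling it tends to zero in $L^{4/3}$ as $y\to\infty$. So $k_\sigma$ has the same properties in $L^4$.

It follows that $K_\sigma\nu=k_\sigma*(v\nu)$ is a compact operator on the space $C_b$ of bounded continuous functions, with range in the space $C_0$ of functions vanishing at infinity. It is continuous in $\sigma$ and tends to zero as $y\to\infty$. Where $1+K_\sigma$ is invertible, we put
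\begin{equation}\label{LS}
F=e^{ix_2\sinh y},\qquad\nu=(1+K_\sigma)^{-1}F,\qquad\mu=\bar F\nu .
\end{equation}
Then $\psi=e^W\mu$ solves $H\psi=0$, and $\mu=1-(\bar Fk_\sigma)*(v\mu)$. Differentiating this equation shows that $\mu-1$ and all its $x$--derivatives belong to $C_0$ and tend to zero uniformly as $y\to\infty$. This will give (i).

We also claim that for $y\leqslant1$
\begin{equation}\label{kdiff}
|k_\sigma-k_\theta|\leqslant Cy,\qquad
\frac{k_\sigma-k_\theta}{y}\to-\frac1{2\pi}\quad\text{locally uniformly as }y\to0 .
\end{equation}
The limit is clear from \eqref{green}. For $x_1\geqslant-y^{-2}$ the bound follows from \eqref{green}, because $e^{-x_1}G\leqslant C|x_1|^{-1/2}$ and $|e^{-x_1(\cosh y-1)}-1|\leqslant Cy|x_1|^{1/2}$. For $x_1<-y^{-2}$, formula \eqref{green2} shows that both kernels are $O(|x_1|^{-1/2})$, hence $O(y)$.

\emph{Step 2: the circle $T$.} Put $f_t(\theta)=-\int v\phi\,e^{x_1}dx$, so that $f_0=f$. Integrating $\phi=-G*(v\phi)$ in $x_2$ gives
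\[
e^s\int\phi(s,x_2)\,dx_2=-\frac12\int e^{s-|s-x_1|}\,v\phi\,dx\to\frac12f_t(\theta),\qquad s\to+\infty .
\]
So $f_t>0$ by \eqref{phibounds}.

Let $0\leqslant s\leqslant1$ and $(1+sK_\theta)\nu=0$. Then $u=e^{x_1}\nu$ solves $u=-sG*(vu)$. Split $v=v_1+v_2$, with $v_1$ compactly supported and $v_2$ small in $L^{4/3}\cap L^\infty$. The Neumann series for $u=-(1+sGv_2)^{-1}sG*(v_1u)$ converges both in $e^{x_1}L^\infty$ and in $L^2$. Thus $u\in L^2$ and $(sH+(1-s)(1-\Delta))u=0$. Consequently $1+sK_\theta$ is invertible for $s<1$, and the kernel of $1+K_\theta$ is spanned by $e^{-x_1}\phi$. The functional $\ell(\nu)=\int v\phi\,e^{x_1}\nu\,dx$ vanishes on the range of $1+K_\theta$, and $\ell(1)=-f_t(\theta)\neq0$.

\emph{Step 3: a neighborhood of $T$.} Let $P\nu$ be the constant function $\int v\nu\,dx$. We have $\ell(1)\neq0$ and $P(e^{-x_1}\phi)=-f_t(\theta+\pi)\neq0$, so $1+K_\theta+P$ is injective. Hence $R_\sigma=(1+K_\sigma+P)^{-1}$ exists and is continuous in $\sigma$ for small $y\geqslant0$. Put $e_\sigma=R_\sigma1$ and $\delta=1-Pe_\sigma$. Then
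\[
e_\theta=-\frac{e^{-x_1}\phi}{f_t(\theta+\pi)},\qquad Pe_\theta=1,\qquad(1+K_\sigma)e_\sigma=\delta .
\]
Applying $\ell$ to the last equation gives $\delta\,\ell(1)=\ell((K_\sigma-K_\theta)e_\sigma)$. By \eqref{kdiff}, $\delta/y\to-1/(2\pi)$. So $1+K_\sigma$ is invertible for small $y>0$, and
\begin{equation}\label{rankone}
\nu=R_\sigma F+\delta^{-1}(PR_\sigma F)\,e_\sigma .
\end{equation}
Say that a family converges \emph{boundedly} if it is bounded in $C_b$ and converges locally uniformly; all limits here are uniform in $\theta$. The operators $R_\sigma=1-R_\sigma(K_\sigma+P)$ preserve this convergence, and $F\to1$ boundedly. Hence \eqref{rankone} gives $y\nu\to-2\pi e_\theta$ in $C_b$, that is,
\begin{equation}\label{residue2}
y\psi\to\frac{2\pi e^{2t\cos3\theta}}{f_t(\theta+\pi)}\,\phi .
\end{equation}
Next,
\[
\nu-(P\nu)e_\theta=R_\theta\big[F-(K_\sigma-K_\theta)\nu\big].
\]
By \eqref{kdiff} the bracket converges boundedly to $1-Pe_\theta=0$. Therefore, for some $c=O(1/y)$,
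\[
\psi-c\phi=c\phi\big(e^{x_1(\cosh y-1)}-1\big)+e^{x_1\cosh y}\,o(1),
\]
where $o(1)\to0$ boundedly. The first term is $O(y\jx\phi)$ on each half--plane $x_1\leqslant\mathrm{const}$. This proves the second part of (iii) for $\psi-c\phi$. It follows for the gradient because $H(\psi-c\phi)=0$.

\emph{Step 4: there are no exceptional points in $\Pi$.} The operator $|v|^{1/2}k_\sigma\,|v|^{1/2}\sgn v$ is Hilbert--Schmidt. Let $D_s(\sigma)$ be the modified Fredholm determinant of the identity plus $s$ times this operator. It is real and continuous in $(s,\sigma)$, tends to $1$ as $y\to\infty$ uniformly in $s\in[0,1]$, and vanishes exactly where $1+sK_\sigma$ is not invertible. Where $D_1\neq0$ we have
\begin{equation}\label{dbar}
\bar\partial\psi=r\bar\psi,\qquad r=\frac i{4\pi}\int e^{-\overline W}v\psi\,dx,\qquad
\partial\bar\partial\ln|D_1|=-|r|^2 .
\end{equation}
To see this, let first $v$ be compactly supported. Then $\psi+G_\sigma*(v\psi)=e^W$, and the kernels
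\[
\partial G_\sigma(x-x')=\tfrac i{4\pi}e^{W(x)-W(x')},\qquad\bar\partial G_\sigma=\overline{\partial G_\sigma}
\]
have rank one. Differentiating the equation in $\bar\sigma$ gives the first two formulas. Also $\partial\ln|D_1|=\frac i{4\pi}\int v(\mu-1)\,dx$, and applying $\bar\partial$ gives the third. The general case follows by approximating $v$ in $L^1\cap L^{4/3}$. The same applies to the potential $sv$, so $\ln|D_s|$ is superharmonic where $D_s\neq0$.

By Step 2, $D_s>0$ on $T$ for $s<1$. As long as $D_s>0$ on $\Pi\cup T$, the minimum principle gives $D_s\geqslant\min(1,\min_TD_s)$. By continuity from $s=0$, it follows that $D_s>0$ everywhere for all $s<1$. By Step 3, $D_1>0$ in a strip $0<y\leqslant y_0$. For $y\geqslant y_0$ we let $s\to1$ in the inequality $D_s\geqslant\min(1,\min_{y=y_0}D_s)$. Thus $D_1>0$ on $\Pi$, and \eqref{LS} defines $\psi$ for all $\sigma\in\Pi$.

\emph{Step 5: the time dynamics.} By Lemma \ref{local}, $v\in C^1(I;L^1\cap L^\infty)$. So $\mu$ is $C^1$ in $t$, with $\partial_t\mu\in C_0$. By \eqref{manakov}, $H(\partial_t\psi-A\psi)=0$. The function $\nu_1=Fe^{-W}(\partial_t\psi-A\psi)$ belongs to $C_0$, because $w$, $\partial_t\mu$ and the $x$--derivatives of $\mu$ do. Then $(1+K_\sigma)\nu_1$ belongs to $C_0$, and its Fourier transform is supported at the two zeros of $1/\hat k_\sigma$. Hence it vanishes, and so $\partial_t\psi=A\psi$.

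Applying the real operator $\partial_t-A$ to $\bar\partial\psi=r\bar\psi$ gives $\partial_tr=0$. The limit \eqref{residue2} is locally uniform in $t$, so it also satisfies $\partial_tu=Au$. Since $\phi$ satisfies the same equation, the factor in front of $\phi$ does not depend on $t$. This gives \eqref{residue}.

\emph{Step 6: the function $r$.} We may now take $t=0$, when $v$ is a Schwartz function and $r=\frac i{4\pi}\int F^2v\mu\,dx$. Integration by parts in $x_2$ gives the decay as $y\to\infty$. Since $G_{\sigma+\pi}(x)=G_\sigma(-x)$, transposing the integral equation gives
\[
\int e^{\overline{W(\sigma)}}v\,\psi(\sigma+\pi)\,dx=\int e^{-W(\sigma)}v\,\overline{\psi(\sigma)}\,dx .
\]
This is the symmetry of $r$.

By \eqref{green}, $|\nabla_\sigma^jk_\sigma|\leqslant C\jx^j(1+|k_\sigma|)$ for bounded $y\geqslant0$. So $K_\sigma$ and $F$ are of class $C^j$ in $\sigma$, up to $T$, with respect to the space $\jx^{j+1}C_b$. The operators $K_\sigma$ and $P$ map this space into $C_b$, so the inverses used above extend to it. Hence $r$ is smooth in $\Pi$, and $\delta/y$ is smooth and nonzero near $T$. By \eqref{rankone}, $yr$ is smooth up to $T$, where it equals $\frac i{4\pi}P(-2\pi e_\theta)=-\frac i2$.
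\end{proof}

\begin{proof}[Proof of Lemma \ref{partner}]
The form $\phi*d\psi-\psi*d\phi$ on $\R^2$, where $*$ is the Hodge star, is closed. By \eqref{phibounds} it decays exponentially in a sector around the direction $-\omega$. Formula \eqref{moutard} says that $\tpsi=iS/\phi$, where $S$ is the primitive which vanishes at infinity in this sector. From $dS=\phi^2*d(\psi/\phi)$ we get $\operatorname{div}(\phi^{-2}\nabla S)=0$, which is the equation $\tilde H\tpsi=0$.

For $\sigma$ in a small disk, $S$ can be computed along one fixed ray. The map $\psi\mapsto S$ is then a real linear operator independent of $\sigma$. So $\bar\partial S=r\bar S$, and $\bar\partial\tpsi=-r\overline{\tpsi}$.

The integral in \eqref{moutard} does not change when $\psi$ is replaced by $\psi-c\phi$. Lemma \ref{direct}(iii) and dominated convergence show that $\tpsi\to0$ as $y\to0$. Further,
\[
\tmu(x)=\int_0^\infty e^{-s\cosh y}\,\frac{\phi(x-s\omega)}{\phi(x)}
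\big[\mu\sinh y-i\partial_\perp\mu+i\mu\,\partial_\perp\ln\phi\big](x-s\omega)\,ds .
\]
Here $\phi(x-s\omega)/\phi(x)$ is at most $C(1+s)^{1/2}e^s$, and it is bounded below for $s\leqslant1$. With Lemma \ref{direct}(i) this shows that $\tmu\to1$ as $y\to\infty$. It also shows that, for fixed $\sigma$, $\tmu$ is bounded and $\liminf_{|x|\to\infty}\Re\tmu>0$, because $\partial_\perp\ln\phi$ is real. So \eqref{positive} holds for large $|x|$.

For a complex number $b\neq0$ put $J_b=\Re(be^W\mu)+i\Im(be^W\tmu)$. At a given point, $\Re(\mu\overline{\tmu})=0$ if and only if $J_b=0$ for some $b$. The relation $dS=\phi^2*d(\psi/\phi)$ gives
\[
\partial_{\bar z}J_b=(\partial_{\bar z}\ln\phi)\,\overline{J_b}.
\]
On a large circle, the linear homotopy from $(\mu,\tmu)$ to $(1,1)$ keeps $\Re(\mu\overline{\tmu})$ positive. So $J_b$ has there the winding number of $be^W$, which is zero. By the similarity principle $J_b$ has no zeros, and \eqref{positive} follows.
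\end{proof}

\begin{proof}[Proof of Lemma \ref{boundary}]
The function $\chi$ is smooth in $\Pi$. Applying $4\partial$ to the equation and taking the real part gives
\[
\Delta_\sigma h=4\Re\big[(|r|^2-\partial r)\bar\chi\big].
\]
The terms of order $y^{-2}$ cancel in $|r|^2-\partial r$, so $y(|r|^2-\partial r)$ is smooth up to $T$. The real part of the equation itself is
\[
(yg)_y=y\,(h_\theta-2h\Re\rho-2g\Im\rho).
\]
These two identities give \eqref{hg}; the convergence of the integral follows from the gradient bound below.

For $y\leqslant1$ we have $|\Delta_\sigma h|\leqslant C/y$. The barrier $y\ln(e/y)$ gives $|h|\leqslant Cy\ln(e/y)$, and interior estimates give $|\nabla h|\leqslant C\ln(e/y)$. Then \eqref{hg} shows that $|\chi|\leqslant Cy\ln(e/y)$. So $\Delta_\sigma h\in L^4$ near $T$, and $h\in C^{1,1/2}$ up to $T$. Both $h/y$ and $g/y$ are averages over a vertical segment and have the regularity of $\nabla h$. Hence $\Phi\in C^{1/2}$. Schauder estimates now give $h\in C^{2,1/2}$, and so $\Phi\in C^{1,1/2}$.

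On $T$ we have $g/y=0$, since $h=h_\theta=0$ there. Finally, $\bar\partial\Phi=y^{-1}\Im\Phi+\rho\bar\Phi$. At a zero of $\Phi$ on $T$ this reads $\frac12(\Phi_\theta+i\Phi_y)=\Im\Phi_y$. As $\Phi_\theta$ is real, we obtain $\Phi_y=\frac i3\Phi_\theta$.
\end{proof}

\section{Proofs of Lemma \ref{bounds} and Lemma \ref{limit}}\label{proofs2}
We have
\begin{equation}\label{mueq}
\bar\partial\tmu=-re^{-2i\Im W}\overline{\tmu},\qquad|r|\leqslant C/y .
\end{equation}
The modulus of the coefficient does not depend on $x,t$. For a disk $U\subset\Pi$ let $\|\cdot\|_U$ be the $L^4$ norm with respect to the normalized area measure, and let $cU$ be the concentric disk dilated by $c$. Suppose that $U$ has its center at height $y_0$ and radius $\varrho\leqslant y_0/2$. The Calder\'on--Zygmund and Morrey inequalities give
\begin{equation}\label{interior}
\sup_{U/2}|\tmu|+\varrho^{1/2}[\tmu]_{C^{1/2}(U/2)}+\varrho\|\nabla\tmu\|_{U/2}\leqslant C\|\tmu\|_U .
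\end{equation}
By \eqref{Qdef} it follows that
\begin{equation}\label{wkb}
\|W'\tmu+iQ\|_{U/2}\leqslant C\varrho^{-1}\|\tmu\|_U .
\end{equation}
In the variable $\lambda$, the coefficient of \eqref{mueq} is $O(|\lambda|^j)$ at the origin for every $j$. Also $\tmu=1$ at $\lambda=0$, and $\tmu$ has no zeros by \eqref{positive}. The similarity principle therefore applies in each disk $|\lambda|\leqslant e^{-y_1}$, uniformly in $x,t$. In particular,
\begin{equation}\label{maxprinciple}
\sup_{y\geqslant y_1}|\tmu|\leqslant C(y_1)\max_{y=y_1}|\tmu| .
\end{equation}

\begin{proof}[Proof of Lemma \ref{bounds}]
Put $\|Q\|=\max_{0\leqslant y\leqslant2}|Q|$.

\emph{Step 1.} We show that
\begin{equation}\label{key}
|\tmu|\leqslant C\|Q\|\min(y,1)\quad\text{on }\Pi .
\end{equation}
The number $\Lambda=\sup_{0<y\leqslant1}|\tmu|/y$ is finite by Lemma \ref{boundary}, and $|\tmu|\leqslant C\Lambda\min(y,1)$ by \eqref{maxprinciple}. So we may assume that $\Lambda\geqslant\|Q\|$. Choose $\sigma_0=\theta_0+iy_0$ with $y_0\leqslant1$ and $|\tmu(\sigma_0)|\geqslant\Lambda y_0/2$, and let $U$ have center $\sigma_0$ and radius $y_0/2$.

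By \eqref{interior}, $|\tmu|\geqslant\Lambda y_0/4$ on $cU$ for a fixed $c>0$. By \eqref{wkb}, $\|W'\tmu\|_{U/2}\leqslant C\Lambda$. Hence $\|y_0W'\|_{cU}\leqslant C$. Cauchy's estimates give $y_0^j|W^{(j)}(\sigma_0)|\leqslant C$ for $1\leqslant j\leqslant4$. Since $(\partial^2+1)(\partial^2+9)W'=0$, it follows that $y_0|W'|\leqslant C$ on $2U$. Thus $W$ varies by $O(1)$ on the segment from $\theta_0$ to $\sigma_0$. The second inequality in \eqref{Qest} now gives $|\tmu(\sigma_0)|\leqslant Cy_0\|Q\|$, so $\Lambda\leqslant C\|Q\|$.

\emph{Step 2.} Take any sequence $(x_n,t_n)\in\R^2\times I$, and put
\[
m_n=N_n\tmu_n/\|Q_n\|,\qquad q_n=Q_n/\|Q_n\| .
\]
We pass to subsequences freely. By \eqref{key}, $|m_n|\leqslant CN_n\min(y,1)$. We claim that $m_n$ is bounded on every set $y\geqslant y_1>0$.

This is clear if $N_n$ is bounded. Otherwise we may assume that $N_n\to\infty$ and $p_n=W_n/N_n\to p\neq0$. Choose $y_1<1$, as small as desired, so that $p'$ has no zeros on the line $y=y_1$. On small disks of fixed radius centered on this line, \eqref{wkb} gives $\|p_n'm_n+iq_n\|_{U/2}\leqslant C$. So $m_n$ is bounded on the line by \eqref{interior}, and above it by \eqref{maxprinciple}. This proves the claim.

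By \eqref{Qdef} and \eqref{interior}, $q_n$ is then bounded in $L^4$ on $0\leqslant y\leqslant3$. By \eqref{Qest} and \eqref{key}, $\bar\partial q_n$ is uniformly bounded there. As $q_n$ is real on $T$, it extends by the reflection $q_n(\bar\sigma)=\overline{q_n(\sigma)}$ with the same bounds. Thus we may assume that $q_n\to q$ uniformly on $0\leqslant y\leqslant2$, with $\max|q|=1$. We may also assume that $m_n\to m$ locally uniformly in $|\lambda|<1$.

If $m$ were zero, \eqref{Qdef} would give $q=0$. So $m\not\equiv0$. The functions $m_n$ have no zeros, so by the similarity principle and Hurwitz's theorem $m$ has no zeros in $|\lambda|<1$. In particular $N_n/\|Q_n\|=m_n|_{\lambda=0}$ has a finite nonzero limit. Since the sequence was arbitrary, we have uniformly in $x,t$
\begin{equation}\label{uniform}
\|Q\|\leqslant CN,\qquad|\tmu|\leqslant CNy,\qquad\sup_{y\geqslant1}|\tmu|\leqslant C .
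\end{equation}

\emph{Step 3.} Write \eqref{mueq} as $\partial_{\bar\lambda}\tmu=b\overline{\tmu}$. Every $x$--derivative of $b$ is $O(|\lambda|^j)$ for all $j$, uniformly in $x,t$. The Cauchy--Pompeiu formula gives $\tmu=1+a\lambda+o(\lambda)$ as $\lambda\to0$, locally uniformly in $x$, where
\begin{equation}\label{aformula}
a(x,t)=\frac1{2\pi i}\oint_{|\lambda|=1/e}\frac{\tmu}{\lambda^2}\,d\lambda
-\frac1\pi\iint_{|\lambda|<1/e}\frac{b\overline{\tmu}}{\lambda^2}\,d\Re\lambda\,d\Im\lambda .
\end{equation}
By \eqref{uniform}, $a$ is bounded. The equation $\tilde H\tpsi=0$ reads
\[
\Delta\tmu+2(\lambda\partial_z+\lambda^{-1}\partial_{\bar z})\tmu=\tilde v\tmu ,
\]
and letting $\lambda\to0$ in the sense of distributions gives $\tilde v=2\partial_{\bar z}a$.

The right side is therefore $2\partial_{\bar z}(a\tmu)-2a\partial_{\bar z}\tmu$. Interior elliptic estimates on disks of radius $|\lambda|$ in the $x$--plane bound the $W^{1,4}$ norm of $\tmu$ on unit disks by a power of $1/|\lambda|$. By \eqref{aformula}, $a$ is then bounded in $W^{1,4}$ on unit disks. If $a$ is bounded in $W^{k,4}$ with $k\geqslant1$, then $\tilde v$ is bounded in $W^{k-1,4}$. Hence $\tmu$ is bounded in $W^{k+1,4}$ by a power of $1/|\lambda|$, and $a$ is bounded in $W^{k+1,4}$.

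So all derivatives of $\tilde v$ are bounded uniformly in $x,t$. Harnack's inequality and interior estimates for the positive solution $1/\phi$ of $\tilde H(1/\phi)=0$ now bound the derivatives of $\ln\phi$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{limit}]
Put $p_n=W_n/N_n$ and $q_n=Q_n/N_n$. By Step 2 of the previous proof, along a subsequence $q_n\to q$ uniformly on $0\leqslant y\leqslant2$, and $\tmu_n\to m$ locally uniformly in $|\lambda|<1$. The function $m$ has no zeros and equals $1$ at $\lambda=0$.

Since $p$ has finitely many critical points, $e^{-2i\Im W_n}\to0$ weakly. So $m$ is holomorphic by \eqref{mueq}, and $q=ip'm$ by \eqref{wkb}. As $q$ is real on $T$, it extends holomorphically across $T$, and $m$ extends meromorphically. Call $\theta_0\in T$ \emph{regular} if $d=p'(\theta_0)\neq0$ and $q_0=q(\theta_0)>0$. All but finitely many points are regular.

\emph{Step 1: the boundary layer.} Let $\theta_0$ be regular, and put
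\[
M(X)=-\frac id\Big(1-e^{-idX}\,\frac{\sin dX}{dX}\Big),\qquad X>0 .
\]
This function has no zeros, and $\Re M=\sin^2(dX)/(d^2X)\geqslant0$. Also $M(X)\sim X$ as $X\to0$, and $M(\infty)=-i/d$. We claim that
\begin{equation}\label{layer}
\lim_{\eta\to0}\ \limsup_{n\to\infty}\ \sup_{0<y\leqslant\eta}
\Big|\frac{\tmu_n(\theta_0+iy)}{q_0M(N_ny)}-1\Big|=0 .
\end{equation}
It suffices to treat sequences $y_n\to0$ for which $X_n=N_ny_n$ is either bounded or tends to infinity.

Let $X_n$ be bounded, and write $\tpsi_n=h+ig$. For $0\leqslant s\leqslant y_n$, formula \eqref{Qdef} gives
\[
(h_y+ih_\theta)(\theta_0+is)=N_ne^{W_n(\theta_0)}\big(q_0e^{idN_ns}+o(1)\big).
\]
We integrate the real part to find $h$, and use \eqref{hg} to find $g$. The result is
\[
\tpsi_n(\theta_0+iy_n)=q_0e^{W_n(\theta_0)}\Big(\frac{\sin dX_n}d+i\,\frac{\sin dX_n-dX_n\cos dX_n}{d^2X_n}+o(X_n)\Big).
\]
Dividing by $e^{W_n(\theta_0+iy_n)}=e^{W_n(\theta_0)+idX_n+o(1)}$ gives $\tmu_n=q_0M(X_n)+o(X_n)$, as required.

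Let $X_n\to\infty$, and let $U$ have center $\theta_0+iy_n$ and radius $y_n/2$. By \eqref{uniform}, $\|\tmu_n\|_U\leqslant CX_n$. Since $p_n'\to d\neq0$ on $U$, inequality \eqref{wkb} gives $\|\tmu_n\|_{U/2}\leqslant C$. A second application gives $\|p_n'\tmu_n+iq_n\|_{U/4}\leqslant C/X_n\to0$. By the H\"older bound in \eqref{interior}, $\tmu_n(\theta_0+iy_n)\to-iq_0/d$. This proves \eqref{layer}.

\emph{Step 2: identification of the limit.} For fixed $n$, formulas \eqref{residue} and \eqref{positive} show that $\tmu_n$ takes no negative values in a neighborhood of $T$. Let $\beta_n$ be the continuous branch of $\arg\tmu_n$ in $|\lambda|<1$ which is the principal value in this neighborhood.

Let $\theta_0$ be regular. By \eqref{layer} and $\Re M\geqslant0$, for small $\eta$ and large $n$ the function $\tmu_n$ takes no negative values on the segment $\theta_0+i(0,\eta]$. So $|\beta_n|<\pi$ on this segment. Along a further subsequence, $\beta_n$ therefore converges to a branch $\beta$ of $\arg m$, and $|\beta(\theta_0+i0)|\leqslant\pi$ at every regular point. Since $m(\theta_0)=-iq_0/d$, we obtain
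\[
\beta(\theta_0+i0)=-\frac\pi2\sgn p'(\theta_0).
\]
The harmonic function $\beta$ is bounded, because $m$ is meromorphic across $T$. It is thus determined by these boundary values, and so $m=m_p$ and $q=q_p$ by \eqref{mp}. The limit does not depend on the subsequence. Hence the first assertion in \eqref{Qlimit}, the convergence $\tmu_n\to m_p$ and \eqref{layer} all hold for the full sequence.

\emph{Step 3: positivity.} For fixed $\theta$ and $t$, the function $e^WQ=\lim_{y\to0}\tpsi/y$ is a nonnegative solution of $\tilde Hu=0$; the convergence is locally bounded in $x$ by \eqref{uniform}. Step 2 with $x_n=n\omega(\theta)$ and $t_n=t$ gives $Q(\theta;x_n,t)/N_n\to2$. So this solution is not identically zero, and it is strictly positive by Harnack's inequality.

\emph{Step 4: the ratio.} Fix $x$, a point $\theta_*\in T$ and $\varepsilon>0$. Put
\[
\Gamma_n(\sigma)=\frac{\tpsi(\sigma;x_n+x,t_n)}{\tpsi(\sigma;x_n,t_n)},\qquad\gamma_*=e^{x\cdot\omega(\theta_*)} .
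\]
By Lemma \ref{boundary} and Step 3, $\Gamma_n$ is $C^1$ up to $T$ and real on $T$. Choose a rectangle $\theta_-\leqslant\theta\leqslant\theta_+$, $0\leqslant y\leqslant\eta$, with regular points $\theta_-<\theta_*<\theta_+$, so small that $|e^{x\cdot\zeta(\sigma)}-\gamma_*|<\varepsilon/2$ on it.

The sequences $(x_n,t_n)$ and $(x_n+x,t_n)$ have the same limiting phase $p$, and the ratio of their values of $N$ tends to one. By \eqref{layer} and Step 2, the ratio of the two functions $\tmu$ tends to $1$ uniformly on the three sides of the rectangle other than its base. So $|\Gamma_n-\gamma_*|<\varepsilon$ on these sides for large $n$. We show that $|\Gamma_n-\gamma_*|\leqslant\varepsilon$ on the base as well.

Let $\gamma\in\R$, $|\gamma-\gamma_*|>\varepsilon$, be a regular value of $\Gamma_n$ on the base. Lemma \ref{boundary} applies to
\[
\chi=\tpsi(\cdot\,;x_n+x,t_n)-\gamma\,\tpsi(\cdot\,;x_n,t_n),\qquad
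\Phi=\frac\chi y=(\Gamma_n-\gamma)\,\frac{\tpsi(\cdot\,;x_n,t_n)}y .
\]
The last factor has no zeros in the closed rectangle and is positive on the base. On the three other sides $\Gamma_n-\gamma$ stays in the right or in the left half--plane, and it is real at their endpoints. Hence the increment of $\arg\Phi$ along these three sides is zero.

The zeros of $\Phi$ on the base are simple. Near such a zero $\theta_1$, Lemma \ref{boundary} gives
\[
\Phi=\Phi_\theta(\theta_1)\big(\theta-\theta_1+\tfrac i3y\big)+o(|\sigma-\theta_1|).
\]
Traverse the boundary counterclockwise, passing above each of these $n_0$ zeros on a small half--circle. Each half--circle contributes $-\pi$, so the total increment of $\arg\Phi$ is $-\pi n_0$. All interior zeros have positive index, so this increment is nonnegative. Therefore $n_0=0$, that is, $\gamma$ is not attained on the base.

The image of the base is an interval, and regular values are dense by Sard's theorem. So $|\Gamma_n-\gamma_*|\leqslant\varepsilon$ on the base. Covering $T$ by finitely many such bases, we conclude that $\Gamma_n\to e^{x\cdot\omega}$ uniformly on $T$. This is the second assertion in \eqref{Qlimit}.
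\end{proof}

\end{document}
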